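# Quasi-Hopf twistors and the ground states of the XYZ chain

Claude

*Autonomous unpublished manuscript*

**Abstract.** The corner transfer matrix method predicts the ground states of the XYZ chain and the correlations of the eight-vertex model in the ordered regime. It rests on unproved assumptions about the infinite lattice. We dress the level one vertex operators of $U_q(\widehat{\mathfrak{sl}}_2)$ with the infinite product twistor of Jimbo, Konno, Odake and Shiraishi, and show that the dressed operators are unitary for a new inner product. We deduce, throughout the ordered regime, that the chain has exactly two pure periodic ground states, that both have a spectral gap, and that their half-chain density matrices have the predicted spectrum. In particular, we prove the formula for the spontaneous polarization conjectured by Baxter and Kelland in 1974.

## 1 Introduction

### 1.1 The ordered regime

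The XYZ chain has the Hamiltonian
$$H=\sum_{j\in\mathbb Z}\left(J_1\sigma^1_j\sigma^1_{j+1}+J_2\sigma^2_j\sigma^2_{j+1}+J_3\sigma^3_j\sigma^3_{j+1}\right).\tag{1.1}$$
On a ring it commutes with the transfer matrix of the eight-vertex model [1, 2]. When one coupling exceeds the other two in absolute value, one expects two ordered ground states and a spectral gap. Baxter and Kelland [3] conjectured that the order parameter is
$$P_0=\prod_{n\ge1}\left(\frac{1+p^n}{1-p^n}\cdot\frac{1-x^{2n}}{1+x^{2n}}\right)^2,\tag{1.2}$$
where $x$ and $p$ are elliptic parameters for the couplings.

Proofs are available in parts of this regime. The XY chain reduces to free fermions [4], and a neighbourhood of the Ising limit is accessible to perturbation theory [5]. Near the free fermion critical line, renormalization gives critical exponents [6]. On the XXZ line $p=0$, Néel order was proved in [7]. There the order parameter was also obtained by the Bethe ansatz [8], with the condensation of roots established in [9]. For general couplings we know of no proof of (1.2), of the gap, or of the number of ground states.

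### 1.2 Corner transfer matrices

Baxter's corner transfer matrix method [2] predicts that the density matrix of a half chain is proportional to $x^{2D}$, where $D$ has integer spectrum. For the XXZ chain, Davies et al. [10, 11] identified the half-chain space with a level one module of $U_q(\widehat{\mathfrak{sl}}_2)$, and half-infinite transfer matrices with vertex operators. Assuming that such operators exist for the eight-vertex model, Jimbo, Miwa and Nakayashiki [12] derived (1.2). The free field formulas of [13] and the entanglement entropy of [14] use the same assumptions.

Foda et al. [15] proposed commutation relations and normal ordering rules for the elliptic vertex operators. Jimbo, Konno, Odake and Shiraishi [16], following Frønsdal, constructed the operators as formal series in $p^{1/2}$. Their tool is a twistor given by an infinite product of universal $R$ matrices. Their construction provides no Hilbert space and does not relate the operators to states of (1.1).

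### 1.3 The present work

We use this twistor to construct the ground states. The main point is positivity. On a level one module, the twistor dresses the type I and type II vertex operators by products with different ratios. Both products converge precisely in the ordered regime $|p|<x^2$. Comparing the two types shows that the contravariant form cannot degenerate there, so it is positive definite.

The type I operators then act on a Hilbert space and define a spin chain. The eigenvalues of its transfer matrix are holomorphic on an annulus and unimodular on the boundary. This gives positivity of the energy and the gap. Their winding numbers define an integer-valued conserved charge. Deforming this charge to the Ising Hamiltonian excludes other periodic ground states.

Section 2 states the results. Section 3 constructs the dressed vertex operators, and Section 4 proves their unitarity. Section 5 treats the chain and the eight-vertex model. The Appendix collects the locality estimates that we need.

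## 2 Ground states

### 2.1 The XYZ chain

Let $\mathfrak A$ be the $C^*$-algebra of the infinite chain, and let $\theta$ be the shift from site $j$ to site $j+1$. A state $\omega$ is a *ground state* if $\omega(a^*[H,a])\ge0$ for all local $a$. It is *periodic* if it is invariant under some positive power of $\theta$.

Global rotations permute the $J_a$, and a half-turn on every second site changes two of their signs. In the ordered regime we may therefore assume $|J_1|\le -J_2<J_3$. The case $J_1=-J_2$ is the ferromagnetic XXZ chain, whose pure periodic ground states are two product states. We assume from now on that
$$J_2\le J_1<-J_2<J_3.\tag{2.1}$$
After multiplying $H$ by a positive number, we can write
$$J_1=-\sum_{n\ \rm odd}\frac{x^n-(y/x)^n}{1-y^n},\qquad J_2=-\sum_{n\ \rm odd}\frac{x^n+(y/x)^n}{1+y^n},\qquad J_3=\frac12+\sum_{n\ \rm even}\frac{x^n+(y/x)^n}{1+y^n},\tag{2.2}$$
where $n\ge1$ and
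$$0\le y<x<1,\qquad p=y^2 .$$

Indeed, $y=0$ gives all cases with $J_1=J_2$. For $y>0$, let $k,k',K,K'$ be the moduli and quarter periods of nome $y$, and put $x=y^{1/2}e^{\pi v/2K}$ with $|v|<K'$. The Fourier series of the Jacobi functions give
$$-J_1:-J_2:J_3=k\,{\rm sn}(v,k'):k:{\rm dn}(v,k').$$
Every remaining case of (2.1) is obtained by taking $k^2=(J_2^2-J_1^2)/(J_3^2-J_1^2)$ and ${\rm sn}(v,k')=J_1/J_2$.

### 2.2 Statement of the results

**Theorem 2.1.** *The chain (1.1), (2.2) has two pure ground states $\omega_0,\omega_1$, exchanged by $\theta$, with the following properties.*

1. *Every periodic ground state is a convex combination of $\omega_0$ and $\omega_1$.*
2. *There is $m>0$ such that $\omega_i(a^*[H,a])\ge m\left(\omega_i(a^*a)-|\omega_i(a)|^2\right)$ for all local $a$.*
3. *The algebra of the sites $j\ge1$ acts irreducibly on a Hilbert space $\mathcal H_i$, and on this algebra*
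$$\omega_i(a)=\frac{{\rm tr}_{\mathcal H_i}(x^{2D}a)}{{\rm tr}_{\mathcal H_i}(x^{2D})},\qquad\text{where}\quad {\rm tr}_{\mathcal H_i}\,z^D=\prod_{n\ge1}(1+z^n).$$
4. *We have $\omega_i(\sigma^3_j)=(-1)^{i+j}P_0$, with $P_0$ given by (1.2).*

The action in part 3 is given by vertex operators; see (5.1). Thus all correlation functions are given by the trace formula postulated in [12].

For example, $y=x^2$ gives $J_1=0$, and (1.2) becomes the known value $(1-J_2^2/J_3^2)^{1/4}$ for the XY chain.

**Corollary 2.2.** *Consider the eight-vertex model with positive weights $a,b,c,d$ satisfying $c>a+b+d$. Define $x,p$ by*
$$J_1:J_2:J_3=(cd-ab):-(ab+cd):\tfrac12(c^2+d^2-a^2-b^2).$$
*On a torus, let first the height and then the width tend to infinity. The correlations of the vertical arrows $\varepsilon_j=\pm1$ in a row converge to those of the $\sigma_j^3$ in the state $\frac12(\omega_0+\omega_1)$. In particular,*
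$$\lim_{j\to\infty}(-1)^j\langle\varepsilon_0\varepsilon_j\rangle=P_0^2 .$$

The proofs are completed in Section 5. We make no assertion about non-periodic ground states or the exact size of the gap.

## 3 Elliptic vertex operators

### 3.1 The quantum affine algebra

Put $q=-x$, fix $\log q$, and write $(z;p)=\prod_{n\ge0}(1-zp^n)$. The algebra $U_q(\widehat{\mathfrak{sl}}_2)$ has generators $e_i,f_i,h_i$ ($i=0,1$). With $t_i=q^{h_i}$, the coproduct is
$$\Delta e_i=e_i\otimes1+t_i\otimes e_i,\qquad \Delta f_i=f_i\otimes t_i^{-1}+1\otimes f_i .$$
Set $c=h_0+h_1$ and $\eta=(h_1-h_0)/2$. Let $\tau$ be the automorphism exchanging the indices $0$ and $1$.

The module $V_\zeta=\mathbb Cv_+\oplus\mathbb Cv_-$ has $c=0$, $\eta v_\pm=\pm v_\pm$ and
$$e_1v_-=\zeta v_+,\quad e_0v_+=\zeta v_-,\quad f_1v_+=\zeta^{-1}v_-,\quad f_0v_-=\zeta^{-1}v_+ .$$
In a tensor product of two such modules we use the basis
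$$b_0^\pm=v_+\otimes v_-\pm v_-\otimes v_+,\qquad b_1^\pm=v_+\otimes v_+\pm v_-\otimes v_- .$$
The vector $b_0^+$ spans a trivial submodule of $V_{x\zeta}\otimes V_\zeta$.

We take the universal $R$ matrix in the principal gradation, denoted $\widetilde{\mathcal R}'$ in [16, §2.3]:
$$\mathcal R(z)=Q^{-1}\sum_{d\ge0}z^d\,\mathcal C_d,\qquad Q=q^{\eta\otimes\eta/2},\qquad \mathcal C_0=1 .$$
Each $\mathcal C_d$ is a finite sum of terms of *degree* $d$. Such a term has, apart from Cartan factors, $d$ generators $e_i$ in the first component and $d$ generators $f_i$ in the second. The element $\mathcal R(z)$ commutes with $\Delta\eta$, is fixed by $\tau\otimes\tau$, and is sent to $1$ by the counit in either component. It satisfies
$$(\Delta\otimes1)\mathcal R(z)=\mathcal R^{13}(zq^{-c_2/2})\mathcal R^{23}(z),\qquad (1\otimes\Delta)\mathcal R(z)=\mathcal R^{13}(zq^{c_2/2})\mathcal R^{12}(z),\tag{3.1}$$
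$$\mathcal R^{12}(z)\mathcal R^{13}(zz'q^{-c_2/2})\mathcal R^{23}(z')=\mathcal R^{23}(z')\mathcal R^{13}(zz'q^{c_2/2})\mathcal R^{12}(z).\tag{3.2}$$
Subscripts on $c$ and $\eta$ indicate tensor components.

On $V_1\otimes V_1$, the eigenvalues of $\mathcal R(z)$ on $b_0^+$ and $b_1^+$ are, respectively [16, §3],
$$q^{1/2}\varrho(z^2)\frac{1-z/x}{1-xz}\quad\text{and}\quad q^{-1/2}\varrho(z^2),\qquad \varrho(z)=\frac{(x^2z;x^4)^2}{(z;x^4)(x^4z;x^4)}.\tag{3.3}$$

### 3.2 The twistor

**Definition 3.1.** Put $E_k(z)=(\tau^k\otimes1)\mathcal R(z)^{-1}$ and $\Gamma=q^{\eta^2/8}$. With $z=sq^{c_1}$, set
$$E(s)=\lim_{N\to\infty}E_{2N}(z^{2N})\cdots E_2(z^2)E_1(z),\qquad F(s)=\Delta(\Gamma)^{-1}E(s)\Delta(\Gamma).$$

The product $E(s)$ is the vertex type twistor of [16]. We have added the conjugation by $\Delta(\Gamma)$. It compensates for the fact that the factors tend to $Q^{\pm1}$ rather than to $1$. Cartan corrections of this kind also occur in [17].

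The degree zero part of $F(s)$ is $1$. Its part of degree $d$ is a finite combination of geometric series in powers of $z$. It is therefore holomorphic for $|s|<1$ whenever the first component has level $0$ or $1$. The same holds for $F(s)^{-1}$.

**Proposition 3.2.** *As formal series in $s$,*
$$F^{12}(s)\,(\Delta\otimes1)F(s)=F^{23}(sq^{c_1})\,(1\otimes\Delta)F(s).\tag{3.4}$$

The proof is given in §3.4. We shall take $s=y/q$, so that $|s|<1$ is exactly the condition $y<x$.

Define
$$g_0(w)=\mu(w^2)\frac{(xw;p)}{(pw/x;p)},\qquad g_1(w)=\mu(w^2)\frac{(xyw;p)}{(yw/x;p)},\qquad \mu(z)=\frac{(x^4z;x^4)}{(x^2z;x^4)}\prod_{k\ge1}\varrho(p^kz)^{-1},$$
and define a matrix $\check R(w)$ by
$$\check R(w)\,b_j^\pm=w^j\frac{g_j(\pm w)}{g_j(\pm w^{-1})}\,b_j^\pm .\tag{3.5}$$
A superscript $\circ$ will denote the value at $y=0$.

Since $\tau$ acts on $V_\zeta$ by exchanging $v_\pm$, (3.3) gives
$$F(y)\,b_j^+=\frac{g_j(w)}{g_j^\circ(w)}\,b_j^+\quad\text{on } V_{w\zeta}\otimes V_\zeta .\tag{3.6}$$

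Put $r_0=\min\{x^{-1/2},(x/y)^{1/2}\}>1$. The product formulas show that $g_j$ and $1/g_j$ are holomorphic near $|w|\le1$, that $1/g_j$ is holomorphic for $|w|<r_0^2/x$, and that
$$\frac1{g_0(-1/x)}=\frac1{g_1(\pm1/x)}=0 .\tag{3.7}$$

### 3.3 Dressed vertex operators

Let $M=V(\Lambda_0)\oplus V(\Lambda_1)=\bigoplus_{d\ge0}M_d$, with principal grading operator $D$. Each $V(\Lambda_i)$ has character $\prod_{n\ge1}(1+z^n)$. There are intertwiners, with values in the degreewise completions,
$$\Phi^\circ(\zeta):M\to M\otimes V_\zeta,\qquad \Psi^\circ(\xi):M\to V_{x\xi}\otimes M .$$
They exchange the two summands, and are unique when their leading coefficients are normalized to $1$. Write $\Phi^\circ_\pm,\Psi^\circ_\pm$ for their components. The map
$$\bar\Phi^\circ(\zeta):M\otimes V_{x\zeta}\to M,\qquad u\otimes v_\varepsilon\mapsto\Phi^\circ_{-\varepsilon}(\zeta)u$$
is also an intertwiner.

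Put $w=\zeta_2/\zeta_1$ and $X^\circ(\zeta_1,\zeta_2)=\bar\Phi^\circ(\zeta_1)(\bar\Phi^\circ(\zeta_2)\otimes1)$. We use the following results from the representation theory in [10, 11].

- **(V1)** The matrix elements of $X^\circ$ are Laurent polynomials times $(x^6w^2;x^4)/(x^4w^2;x^4)$.
- **(V2)** The matrix $\check R^\circ(w)$ intertwines $V_{x\zeta_1}\otimes V_{x\zeta_2}$ with $V_{x\zeta_2}\otimes V_{x\zeta_1}$, and $X^\circ(\zeta_2,\zeta_1)=X^\circ(\zeta_1,\zeta_2)(1\otimes\check R^\circ(w))$ by meromorphic continuation.
- **(V3)** $g_0^\circ(x)\,X^\circ(\zeta,x\zeta)(u\otimes b_0^+)=u$.
- **(V4)** With $\gamma(z)=(qz^2;q^4)/(q^3z^2;q^4)$, the following holds, and its matrix elements are Laurent polynomials:
$$\zeta\,\gamma(\xi/\zeta)\,\Phi^\circ_\varepsilon(\zeta)\Psi^\circ_{\varepsilon'}(\xi)=\xi\,\gamma(\zeta/\xi)\,\Psi^\circ_{\varepsilon'}(\xi)\Phi^\circ_\varepsilon(\zeta).$$

**Definition 3.3.** With $F=F(y/q)$, set $\bar\Phi(\zeta)=\bar\Phi^\circ(\zeta)F^{-1}$ and $\Psi(\xi)=F\,\Psi^\circ(\xi)$. Define components $\Phi_\varepsilon(\zeta)$ and $\Psi_\varepsilon(\xi)$ as before.

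In the first expression $F^{-1}$ lowers the degree in $M$, and in the second $F$ raises it. Hence every matrix element involves only finitely many homogeneous parts of the twistor.

Identify both summands of $M$ with $W=V(\Lambda_0)$ by means of $\tau$, and let $|0\rangle$ be the highest weight vector. By $\tau$-symmetry we obtain operators on $W$,
$$\phi(\zeta)=\Phi_+(\zeta)+\Phi_-(\zeta)=\sum_n\phi_n\zeta^{-n},\qquad \psi(\xi)=\Psi_+(\xi)+\Psi_-(\xi)=\sum_n\psi_n\xi^{-n}.$$
The modes $\phi_n,\psi_n$ have degree $-n$, and $\phi_0|0\rangle=\psi_0|0\rangle=|0\rangle$. On $V(\Lambda_i)$,
$$\Phi_\varepsilon(\zeta)=\tfrac12\left(\phi(\zeta)-(-1)^i\varepsilon\,\phi(-\zeta)\right).\tag{3.8}$$
For $y=0$ this follows from conservation of weight. It persists because a term of degree $d$ in $F$ reverses the spin $d$ times. Likewise $\Psi_\pm$ are the two parity components of $\psi$.

Let $[\ \cdot\ ]_j$ denote the part of total degree congruent to $j$ modulo $2$.

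**Proposition 3.4.** *The series $S_j(\zeta_1,\zeta_2)=\zeta_2^{\,j}g_j(w)[\phi(\zeta_1)\phi(\zeta_2)]_j$ have Laurent polynomial matrix elements, and*
$$S_j(\zeta_1,\zeta_2)=S_j(\zeta_2,\zeta_1),\qquad S_0(\zeta,x\zeta)=1,\tag{3.9}$$
$$\zeta\,\gamma(\xi/\zeta)\,\phi(\zeta)\psi(\xi)=\xi\,\gamma(\zeta/\xi)\,\psi(\xi)\phi(\zeta).\tag{3.10}$$

*Proof.* We use (3.4) formally in $s$. The resulting identities between matrix elements hold for $|s|<1$ by analyticity.

Put $X=X^\circ\cdot(1\otimes\Delta)F^{-1}$. The intertwining property and (3.4) give
$$\bar\Phi(\zeta_1)(\bar\Phi(\zeta_2)\otimes1)=X\,F^{23}(y)^{-1}.$$
By (3.6) and (3.8), $S_ju=\zeta_2^{\,j}g_j^\circ(w)X(u\otimes b_j^+)$.

The factor $(1\otimes\Delta)F^{-1}$ acts on each vector by a finite sum. It commutes with intertwiners of the last two components, and is the identity on a trivial submodule of them. Hence $X$ satisfies (V1)–(V3).

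By (V1), the matrix elements of $S_j$ are rational, with poles in $w\in\mathbb C^\times$ at most at $\pm1/x$. By (V2) they are symmetric, so these poles are absent. Property (V3) gives the normalization in (3.9).

Next apply (3.4) on $V_{x\xi}\otimes M\otimes V_{x\zeta}$, where $c_1=0$. It gives
$$(1\otimes\bar\Phi)(\Psi\otimes1)=F\,(1\otimes\bar\Phi^\circ)(\Psi^\circ\otimes1)\,F^{-1}.$$
Also $\Psi\bar\Phi=F\,\Psi^\circ\bar\Phi^\circ F^{-1}$. Thus (3.10) follows from (V4). ∎

### 3.4 Proof of the shifted cocycle condition

We follow the rearrangement argument of [16, §2.4], keeping track of the boundary terms. Products are ordered with indices decreasing from left to right. With $z=sq^{c_1}$, put
$$A_k=E_k^{12}(z^k),\qquad C_l=E_l^{23}(z^lq^{lc_2}),\qquad B_{k,l}=E^{13}_{k+l-1}\left(z^{k+l-1}q^{(l-1/2)c_2}\right).$$
By (3.1), $(1\otimes\Delta)E=\prod_kA_kB_{k,1}$ and $(\Delta\otimes1)E=\prod_lC_lB_{1,l}$. By (3.2), $C_lB_{k+1,l}A_k=A_kB_{k,l+1}C_l$. Repeated use gives
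$$C_lB_{N+1,l}\prod_{k\le N}A_kB_{k,l}=\Big(\prod_{k\le N}A_kB_{k,l+1}\Big)C_lB_{1,l},$$
and hence
$$\prod_{l\le N}C_lB_{N+1,l}\ \prod_{k\le N}A_kB_{k,1}=\prod_{k\le N}A_kB_{k,N+1}\ \prod_{l\le N}C_lB_{1,l}.\tag{3.11}$$

Let $N$ be even, and put $K_l=q^{\eta_1(\eta_2+(-1)^l\eta_3)/4}$. Modulo $s^N$ we have $B_{N+1,l}=K_lK_{l-1}^{-1}$. Since $K_l$ commutes with $C_l$, the first product in (3.11) telescopes, and it tends to $K_0E^{23}(z)K_0^{-1}$.

The third product is treated in the same way, using $K'_k=q^{((-1)^k\eta_1+\eta_2)\eta_3/4}$. We obtain
$$K_0E^{23}(z)K_0^{-1}\,(1\otimes\Delta)E=K_0'E^{12}K_0'^{-1}\,(\Delta\otimes1)E .$$
Conjugation by $q^{-(\eta_1+\eta_2+\eta_3)^2/8}$ turns this into (3.4). ∎

## 4 Unitarity

### 4.1 A basis

**Lemma 4.1.** *Let $d>0$.*

1. *$W_d=\sum_{n>0}\phi_{-n}W_{d-n}$.*
2. *If $u\in W_d$ and $\psi_nu=0$ for all $n>0$, then $u=0$.*

*Proof.* Let $I_d$ be the span of the degree $d$ components of $\bar\Phi(1)(M_{<d}\otimes V)$. Since $F$ maps $M_{<d}\otimes V$ onto itself, we may compute $I_d$ at $y=0$. There the intertwining property gives $f_iI_d\subset I_{d+1}$.

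The vector $e_1\bar\Phi^\circ(|\Lambda_0\rangle\otimes v_-)$ is a nonzero multiple of $\bar\Phi^\circ(|\Lambda_0\rangle\otimes v_+)=|\Lambda_1\rangle+\cdots$. With $\tau$-symmetry, this gives $I_1=M_1$. Induction proves the first assertion.

Let $I_d'$ consist of those $u\in M_d$ for which $\Psi(1)u$ has no component of degree less than $d$. This space also may be computed at $y=0$, where $e_iI'_d\subset I'_{d-1}$. We have $\Psi^\circ|\Lambda_0\rangle=v_-\otimes|\Lambda_1\rangle+\cdots$ and $f_0v_-\ne0$, so $I_1'=0$. By induction, a vector in $I'_d$ with $d>1$ is killed by $e_0$ and $e_1$, and therefore vanishes. ∎

For a strict partition $\lambda=(\lambda_1>\dots>\lambda_k>0)$, put $\phi_{-\lambda}=\phi_{-\lambda_1}\cdots\phi_{-\lambda_k}$. The next lemma is a normal ordering rule of the kind introduced in [15].

**Lemma 4.2.** *Let operators $\phi_n$ of degree $-n$ satisfy (3.9) on a nonnegatively graded space. Let $v$ have degree zero and satisfy $\phi_0v=v$. Then every $\phi_{n_1}\cdots\phi_{n_k}v$ is a combination of the $\phi_{-\lambda}v$. The coefficients can be chosen real, continuous in $y$, and independent of the space and of $v$.*

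*Proof.* Write $g_j(w)=\sum_lg_{j,l}w^l$. For $m+n\equiv j$ modulo $2$, put
$$N_{m,n}=\sum_{l\ge0}g_{j,l}\,\phi_{m-l}\phi_{n+l}.$$
The symmetry in (3.9) says $N_{m,n}=N_{n-j,m+j}$. The normalization says
$$N_{n,n}+\sum_{l>0}(x^l+x^{-l})N_{n-l,n+l}=\delta_{n,0}.$$
Thus, for $m\ge n$, the product $\phi_m\phi_n$ is a combination of $1$ and of the $\phi_{m-l}\phi_{n+l}$ with $l>0$.

Such a substitution either shortens a word or lowers the degree of one intermediate vector. Words with a negative intermediate degree vanish. The process therefore ends with words satisfying $n_1<\dots<n_k\le0$. ∎

By Lemmas 4.1 and 4.2, the vectors $\phi_{-\lambda}|0\rangle$ span $W$. The character of $W$ shows that they form a basis.

### 4.2 The contravariant form

**Theorem 4.3.** *For $0\le y<x$, the space $W$ has a positive definite inner product, real on the above basis, such that the $W_d$ are orthogonal and*
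$$\phi_{-n}^\dagger=x^n\phi_n .$$

*Proof.* Let $\phi_n,\psi_n$ act on the graded dual $W^*$ as the transposes of $\phi_{-n},\psi_{-n}$. Relations (3.9) and (3.10) are preserved. Lemma 4.2 gives a graded map $G:W\to W^*$ which commutes with all $\phi_n$ and sends $|0\rangle$ to its dual vector.

The form $B(u,u')=G(u)(u')$ is determined by these properties, so it is symmetric. Its Gram matrices in the basis $\phi_{-\lambda}|0\rangle$ are real and continuous in $y$.

We claim that $\Theta_n=G\psi_n-\psi_nG$ vanishes. Write $\gamma(z)=\sum_l\gamma_lz^l$. From (3.10),
$$\sum_{l\ge0}\gamma_l\,\phi_{m-l}\Theta_{n+l}=\sum_{l\ge0}\gamma_l\,\Theta_{n+1-l}\phi_{m-1+l}.\tag{4.1}$$
We have $\Theta_n|0\rangle=0$ for $n\ge0$. Let $n<0$, and suppose $\Theta_{n'}|0\rangle=0$ for all $n'>n$. Then (4.1) gives $\phi_m\Theta_n|0\rangle=0$ for all $m>0$. By Lemma 4.1(1), $\Theta_n|0\rangle=0$.

Now suppose $\Theta(\xi)u=0$. Then (4.1) gives $\gamma(\zeta/\xi)\Theta(\xi)\phi(\zeta)u=0$. The powers of $\zeta$ here are bounded below, so we may divide by $\gamma$. Since the $\phi_n$ generate $W$ from $|0\rangle$, the claim follows.

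Thus $\ker G$ is stable under all $\psi_n$. A nonzero element of minimal degree in $\ker G$ would contradict Lemma 4.1(2). Hence $B$ is nondegenerate for every $y\in[0,x)$, and its signature on $W_d$ is independent of $y$.

It remains to consider $y=0$. Give $M$ the Hermitian form with $e_i^\dagger=qt_if_i$, $h_i^\dagger=h_i$ and highest weight vectors of norm one. On each weight space it is an even power of $q$ times Kashiwara's polarization. In the global basis, that polarization tends to the identity as $q\to0$ [18]. It is nondegenerate for $-1<q<0$, by irreducibility, and hence positive definite.

The operation $\dagger$ is compatible with $\Delta$, and it gives the usual adjoint on $V_\zeta$ when $|\zeta|=1$. Uniqueness of intertwiners therefore gives $\Phi_\varepsilon^\circ(\zeta)^\dagger=\Phi^\circ_{-\varepsilon}(\zeta/x)$. So at $y=0$ this positive form equals $x^dB$ on $W_d$.

Consequently $B$ is positive definite on the real span of the basis for all $y$. The Hermitian extension of $\bigoplus_dx^dB|_{W_d}$ has the required properties. ∎

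### 4.3 Bounded vertex operators

Let $\mathcal H=\mathcal H_0\oplus\mathcal H_1$ be the resulting Hilbert completion of $M$. From now on we multiply $\Phi_\varepsilon$ by $g_0(x)^{1/2}$. Let $Y_j^\pm(\zeta_1,\zeta_2)$ be the combination of the products $\Phi_{\varepsilon_1}(\zeta_1)\Phi_{\varepsilon_2}(\zeta_2)$ with the coefficients of $b_j^\pm$.

**Proposition 4.4.** *For $u\in M$, the series $\Phi_\varepsilon(\zeta)u$ converges in $\mathcal H$ when $0<|\zeta|<r_0/x$. For $|\zeta|=1$ it extends to a bounded operator, whose adjoint extends $\Phi_{-\varepsilon}(\zeta/x)$, and*
$$\sum_\varepsilon\Phi_\varepsilon(\zeta)^\dagger\Phi_\varepsilon(\zeta)=1,\qquad \Phi_\varepsilon(\zeta)\Phi_{\varepsilon'}(\zeta)^\dagger=\delta_{\varepsilon\varepsilon'},\qquad \Phi_\varepsilon(\zeta)=\zeta^D\Phi_\varepsilon(1)\zeta^{-D}.\tag{4.2}$$
*For $|\zeta_1|=|\zeta_2|=1$,*
$$Y_j^\pm(\zeta_2,\zeta_1)=w^j\frac{g_j(\pm w)}{g_j(\pm w^{-1})}\,Y_j^\pm(\zeta_1,\zeta_2).\tag{4.3}$$

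*Proof.* By (3.8), on each summand $Y_j^\pm$ is a constant multiple of $[\phi(\zeta_1)\phi(\pm\zeta_2)]_j$. Its matrix elements are thus Laurent polynomials divided by $g_j(\pm w)$. Their series converge for $0<|w|<r_0^2/x$.

For homogeneous $u$, the squared norm of $\phi(\zeta)u$ is such a series at $w=x|\zeta|^2$. This proves the convergence statement. The normalization in (3.9) gives the first identity in (4.2). So $\Phi(\zeta):\mathcal H\to\mathcal H\otimes\mathbb C^2$ is an isometry for $|\zeta|=1$.

At $w=1/x$, equations (3.7) and (3.9) show that $Y_0^-$ and $Y_1^\pm$ vanish, while $Y_0^+$ is a scalar. Hence the projection $\Phi(\zeta)\Phi(\zeta)^\dagger$ is a scalar, and it equals $1$. The last identity in (4.2) expresses the grading, and (4.3) follows from (3.9). ∎

## 5 The spin chain

### 5.1 Local operators

Write $\Phi_\varepsilon=\Phi_\varepsilon(1)$, and put $\theta(A)=\sum_\varepsilon\Phi_\varepsilon^\dagger A\Phi_\varepsilon$ for $A\in B(\mathcal H)$. By (4.2), $\theta$ is an endomorphism and $\Phi_\varepsilon\theta(A)=A\Phi_\varepsilon$. The algebra $\mathfrak A_+$ of the sites $j\ge1$ acts on each $\mathcal H_i$ by
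$$E_{\varepsilon_1\varepsilon_1'}\otimes\cdots\otimes E_{\varepsilon_n\varepsilon_n'}\ \longmapsto\ \Phi_{\varepsilon_1}^\dagger\cdots\Phi_{\varepsilon_n}^\dagger\Phi_{\varepsilon_n'}\cdots\Phi_{\varepsilon_1'},\tag{5.1}$$
where the $E_{\varepsilon\varepsilon'}$ are matrix units. On $\mathfrak A_+$, the endomorphism $\theta$ is the shift.

As in [10, 11], we represent the whole chain on a space of operators. Let $\mathcal F_i$ be the space of Hilbert–Schmidt operators on $\mathcal H_i$, and let $\mathcal F=\mathcal F_0\oplus\mathcal F_1$. The algebra $\mathfrak A_+$ acts by left multiplication. The matrix unit $E_{\varepsilon\varepsilon'}$ at site $1-j$ acts as right multiplication by $E_{-\varepsilon',-\varepsilon}$ at site $j$.

For $|\zeta|=1$ define
$$T(\zeta)A=\sum_\varepsilon\Phi_\varepsilon(\zeta)\,A\,\Phi_{-\varepsilon}(\zeta).$$
By (4.2), $T(\zeta)$ is unitary and $T(1)^{-1}aT(1)=\theta(a)$ for $a\in\mathfrak A$. The $T(\zeta)$ commute. Indeed, $T(\zeta_1)T(\zeta_2)A$ is a fixed linear combination of the expressions $Y_j^\pm(\zeta_1,\zeta_2)AY_j^\pm(\zeta_2,\zeta_1)$, and these are symmetric by (4.3).

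Let $\Omega_i\in\mathcal F_i$ be $x^D$ divided by its norm, and let $\omega_i$ be the corresponding state. Since $\Phi_\varepsilon(\zeta)x^D=x^D\Phi_{-\varepsilon}(\zeta)^\dagger$, we have
$$T(\zeta)\Omega_i=\Omega_{1-i}.$$
Put $\Omega=(\Omega_0+\Omega_1)/\sqrt2$. Its state $\omega=\frac12(\omega_0+\omega_1)$ is translation invariant.

The matrix $\check R(e^{it})$ is unitary. Write $\check R(e^{it})=1+it\,\mathsf h+O(t^2)$. We have
$$w\partial_w\log\frac{(xw;p)}{(pw/x;p)}=-\sum_{n\ge1}\frac{x^n-p^nx^{-n}}{1-p^n}w^n,\qquad w\partial_w\log\frac{(xyw;p)}{(yw/x;p)}=\sum_{n\ge1}\frac{y^n(x^{-n}-x^n)}{1-p^n}w^n .$$
The factor $\mu$ contributes only a scalar to $\mathsf h$. The operator $\sum_aJ_a\sigma^a\otimes\sigma^a$ has eigenvalues $\pm(J_1+J_2)-J_3$ on $b_0^\pm$ and $\pm(J_1-J_2)+J_3$ on $b_1^\pm$. Comparison with (3.5) gives
$$\mathsf h=\sum_aJ_a\,\sigma^a\otimes\sigma^a+\text{const},$$
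with the couplings (2.2).

Set $L_1=\theta(e^{itD})e^{-itD}$ and $L_j=\theta^{j-1}(L_1)$. Then $\Phi_\varepsilon(e^{it})=\Phi_\varepsilon L_1$, and $L_{n+1}$ commutes with the first $n$ sites. Equation (4.3) at $(\zeta_1,\zeta_2)=(1,e^{it})$ says $L_2=\check R_{12}L_1$, where $\check R=\check R(e^{it})$. Hence
$$L_j=\check R_{j,j+1}^{-1}\cdots\check R_{n,n+1}^{-1}L_{n+1}.\tag{5.2}$$

### 5.2 The spectrum

**Lemma 5.1.** *The space $\mathcal F$ can be realized as an $L^2$ space on which $T(\zeta)$ is multiplication by $\lambda(\zeta)$. At almost every point, $\lambda$ is holomorphic for $r_0^{-1}<|\zeta|<r_0/x$, and*
$$|\lambda(\zeta)|=1,\qquad\lambda(\zeta)\lambda(\zeta/x)=1\qquad(|\zeta|=1).$$

*Proof.* Diagonalize the commuting unitaries $T(\zeta)$. Let $A=|u\rangle\langle u'|\in\mathcal F$ with $u,u'\in M$. By Proposition 4.4, $T(\zeta)A$ extends to an $\mathcal F$-valued holomorphic function $\sum_nA_n\zeta^n$ on the stated annulus. For $|\zeta|=1$, its value at $\zeta/x$ is $T(\zeta)^{-1}A$.

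The sum $\sum_n\|A_n\|r^n$ is finite for every radius $r$ in the annulus. So the series is holomorphic at almost every point of the measure space. Where $A\ne0$, divide it by $A$ to define $\lambda$.

A countable family of such $A$ is total in $\mathcal F$. Outside one null set, the resulting definitions agree and satisfy the two identities on a countable dense subset of the unit circle. Continuity and the identity theorem finish the proof. ∎

Reflection in the two boundary circles shows that the zeros $\zeta_1,\dots,\zeta_\ell$ of $\lambda$ in $1\le|\zeta|\le1/x$ lie in the compact set
$$r_0\le|\zeta|\le1/(xr_0).\tag{5.3}$$
If $\mathcal G$ is the Green function of $1<|\zeta|<1/x$, then $-\log|\lambda(\zeta)|=\sum_k\mathcal G(\zeta,\zeta_k)$. Define the real multiplication operator
$$\mathbf H(t)=-\frac{\zeta\lambda'(\zeta)}{\lambda(\zeta)}\Big|_{\zeta=e^{it}}=\sum_{k=1}^{\ell}\partial_r\mathcal G(re^{it},\zeta_k)\Big|_{r=1}.$$
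The normal derivative of $\mathcal G$ is continuous and strictly positive. By (5.3), there are constants $0<m\le m'$ such that
$$m\,\ell\le\mathbf H(t)\le m'\ell .\tag{5.4}$$

Put $\mathbf H=\mathbf H(0)$ and
$$\mathbf N=\frac1{2\pi}\int_0^{2\pi}\mathbf H(t)\,dt .$$
This is minus the winding number of $\lambda$ on the unit circle. Therefore
$$e^{2\pi i\mathbf N}=1,\qquad 0\le\mathbf N\le(m'/m)\,\mathbf H .\tag{5.5}$$

**Proposition 5.2.** *For local $a$ we have $\mathbf H\,a\Omega_i=[H,a]\Omega_i$. Moreover, $\ker\mathbf H\cap\mathcal F_i=\mathbb C\Omega_i$.*

*Proof.* Apply (5.2) to the left and right multiplications in $Z(t)=T(1)^{-1}T(e^{it})$. This gives
$$Z(t)=L'\,\check R^{-1}_{1-n,2-n}\cdots\check R^{-1}_{0,1}\check R^{-1}_{1,2}\cdots\check R^{-1}_{n,n+1}\,L'',$$
where the unitaries $L',L''$ commute with the sites $2-n,\dots,n$.

Choose $n$ so that these sites support both $a$ and $[H,a]$. Then, in norm,
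$$Z(t)aZ(t)^{-1}=a-it[H,a]+O(t^2).$$
Apply this to $\Omega_i$, which is fixed by $Z(t)$. The pointwise derivative of $Z(t)$ at zero is $-i\mathbf H$, so the first assertion follows.

On $\ker\mathbf H$ the function $\lambda$ has no zeros. It is thus constant, and equal to $\pm1$ by Lemma 5.1. For $A\in\ker\mathbf H\cap\mathcal F_i$, it follows that $A'=T(\zeta)A$ is independent of $\zeta$ and that $T(\zeta)A'=A$. By (4.2),
$$\phi_nA=x^nA'\phi_n,\qquad \phi_nA'=x^nA\phi_n .$$

Thus $A|0\rangle$ is killed by all $\phi_n$ with $n>0$. Taking adjoints in Lemma 4.1(1), we see that it is a multiple of $|0\rangle$. After subtracting a multiple of $\Omega_i$, we have $A|0\rangle=0$, and then $A'|0\rangle=0$ by the relation with $n=0$. The displayed relations now show that $A$ kills every basis vector. ∎

In view of (5.4), each $\omega_i$ is a ground state and Theorem 2.1(2) holds.

### 5.3 The half chain

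The Appendix defines the algebra $\mathfrak A_\infty$ of almost local observables and the derivations $\delta_b=\sum_j[\theta^j(b),\,\cdot\,]$. It also constructs the automorphism group $\beta_t$ generated by the lattice boost
$$K=\sum_jj\,\mathsf h_{j,j+1}.$$
The relation between this operator and corner transfer matrices is discussed in [19].

Define $\mathbf K$ on $\mathcal F$ by $e^{it\mathbf K}A=e^{itD}Ae^{-itD}$. We have $e^{itD}=L_1^{-1}\cdots L_n^{-1}\theta^n(e^{itD})$. By (5.2), for local $a\in\mathfrak A_+$,
$$e^{itD}ae^{-itD}=a+it[K,a]+O(t^2).$$
Using this on both halves of the chain gives $\mathbf Ka\Omega=[K,a]\Omega$ for all local $a$. Since $\mathbf K$ and $\mathbf H$ are closed, this identity and that of Proposition 5.2 extend to $\mathfrak A_\infty$. Thus
$$e^{it\mathbf K}a\Omega=\beta_t(a)\Omega,\qquad \mathbf Ha\Omega=\delta_{\mathsf h}(a)\Omega\qquad(a\in\mathfrak A_\infty).\tag{5.6}$$

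The boost has no term on the bond $(0,1)$, and $x^D$ has dense range. Hence $\mathrm{Ad}\,e^{itD}$ agrees with $\beta_t$ on $\mathfrak A_+$ and preserves this algebra.

**Proposition 5.3.** *The algebra $\mathfrak A_+$ acts irreducibly on each $\mathcal H_i$.*

*Proof.* Let $\mathcal N$ be its commutant in $B(\mathcal H_0)\oplus B(\mathcal H_1)$. An operator commuting with the first site lies in the image of $\theta$. It follows that $\theta$ restricts to an automorphism of $\mathcal N$.

This automorphism preserves the faithful normal functional ${\rm tr}(x^{2D}\,\cdot\,)$. The group $\mathrm{Ad}\,e^{itD}$ preserves $\mathcal N$, so it is, up to rescaling of time, the modular group of this functional on $\mathcal N$. By uniqueness of the modular group, it commutes with $\theta$ there.

Conjugating $\Phi_\varepsilon\theta(A)=A\Phi_\varepsilon$ by $e^{itD}$ now gives
$$\phi_n\theta(A)=A\phi_n\qquad(A\in\mathcal N,\ n\in\mathbb Z).$$
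The relations with $n>0$ show that every $A\in\mathcal N$ acts on $|\Lambda_i\rangle$ by a scalar $\chi_i(A)$. The relation with $n=0$ gives $\chi_i(\theta A)=\chi_{1-i}(A)$. Those with $n<0$ then show that $A$ acts by $\chi_i(A)$ on every basis vector of $\mathcal H_i$. ∎

This proves Theorem 2.1(3). It also shows that $\mathfrak A$ acts irreducibly on $\mathcal F_i$, so $\omega_i$ is pure.

### 5.4 The spontaneous polarization

We can now justify the difference equation argument of [12]. Put
$$f(w)=\sum_nc_nw^n,\qquad c_n={\rm tr}_W(x^{2D}\phi_n\phi_{-n}).$$
The modes are uniformly bounded and $\phi_{-n}=x^n\phi_n^\dagger$, so $0\le c_n\le Cx^n$. Cyclicity of the trace gives $c_{-n}=x^{2n}c_n$. Hence $f$ is holomorphic for $x^3<|w|<1/x$, and $f(x^2/w)=f(w)$. By (4.3),
$$g_0(w)f(w)=g_0(1/w)f(1/w)\qquad(|w|=1).$$

Consider
$$f(w)\prod_{k\ge0}g_0(x^{2k}w)\,g_0(x^{2k+2}/w).$$
This function is holomorphic near $x^2\le|w|\le1$. It is invariant under $w\mapsto x^2/w$, and under $w\mapsto1/w$ on the unit circle. It therefore takes equal values at $w$ and $x^2w$ for $|w|=1$, and its Laurent series is constant.

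By (3.8) and (5.1), $-\omega_0(\sigma_1^3)=f(-x)/f(x)$. Thus
$$-\omega_0(\sigma_1^3)=\prod_{k\ge0}\left(\frac{g_0(x^{2k+1})}{g_0(-x^{2k+1})}\right)^2=\left(\frac{(x^2;x^2)\,(-p;p)}{(-x^2;x^2)\,(p;p)}\right)^2=P_0 .$$
This proves Theorem 2.1(4).

The operators $(-1)^j\sigma^3_j$ asymptotically commute with $\mathfrak A$. By irreducibility,
$$(-1)^j\sigma^3_j\longrightarrow(-1)^iP_0\quad\text{weakly on }\mathcal F_i .\tag{5.7}$$
Since $P_0>0$, the two representations are inequivalent.

### 5.5 Uniqueness

In this subsection, *invariant* means invariant under $\theta$. Define a derivation of $\mathfrak A_\infty$ by
$$\nu=\frac1{2\pi}\int_0^{2\pi}\beta_t\circ\delta_{\mathsf h}\circ\beta_{-t}\,dt .\tag{5.8}$$
Since $e^{it\mathbf K}T(\zeta)e^{-it\mathbf K}=T(e^{it}\zeta)$, we have $\mathbf H(t)=e^{it\mathbf K}\mathbf He^{-it\mathbf K}$. Equations (5.4) and (5.6) then give $\mathbf Na\Omega=\nu(a)\Omega$.

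The algebra $\mathfrak A$ is simple, so it acts faithfully on $\overline{\mathfrak A\Omega}$. Applying the product rule, we see that a derivation or automorphism of $\mathfrak A_\infty$ is determined by its composite with $a\mapsto a\Omega$.

As $\mathbf N$ commutes with $T(1)$, it follows that $\nu$ commutes with $\theta$. By Lemma A.2, $\nu=\delta_{\mathsf n}$ for a self-adjoint $\mathsf n\in\mathfrak A_\infty$. Its flow $\alpha_u=e^{iu\delta_{\mathsf n}}$ satisfies $\alpha_u(a)\Omega=e^{iu\mathbf N}a\Omega$. By (5.5),
$$\alpha_{2\pi}=\mathrm{id}.\tag{5.9}$$

The following proof is a version of quasi-adiabatic continuation [20], with the periodicity (5.9) in place of a gap.

**Proposition 5.4.** *Exactly one invariant state minimizes the expectation of $\mathsf n$.*

*Proof.* Replace $(x,y)$ by $(rx,r^2y)$, where $0\le r\le1$. The couplings (2.2) are analytic in $r$. By (5.8) and Lemmas A.1 and A.2, the corresponding $\mathsf n_r$ form a $C^1$ path in $\mathfrak A_\infty$.

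At $r=0$ we have $\mathsf n_0=\frac12\sigma_0^3\sigma_1^3$. Its only invariant minimizer is the equal mixture of the two Néel states.

Write a dot for $\partial_r$, and put
$$b_r=\frac1{2\pi}\int_0^{2\pi}\alpha_u(\dot{\mathsf n}_r)\,du,\qquad k_r=\frac1{2\pi}\int_0^{2\pi}(2\pi-u)\,\alpha_u(\dot{\mathsf n}_r)\,du,$$
where $\alpha_u$ is the flow of $\mathsf n_r$. Differentiating (5.9) by Duhamel's formula gives $\delta_{b_r}=0$. By Lemma A.3, $b_r$ has the same expectation in every invariant state. Integration by parts gives
$$\dot{\mathsf n}_r=b_r-i\,\delta_{\mathsf n_r}(k_r).$$

For an invariant state $\varphi$, let $\varphi_r$ solve $\dot\varphi_r=-i\varphi_r\circ\delta_{k_r}$ with $\varphi_0=\varphi$. This evolution is by automorphisms commuting with $\theta$, so it is a bijection on invariant states. Invariance implies $\varphi_r(\delta_{\mathsf n_r}k_r)=-\varphi_r(\delta_{k_r}\mathsf n_r)$. Therefore
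$$\frac{d}{dr}\varphi_r(\mathsf n_r)=\varphi_r(b_r).$$
The right side is independent of $\varphi$. Thus the evolution identifies the minimizers at $r=0$ with those at $r=1$. ∎

*Proof of Theorem 2.1(1).* Let $\varphi$ be invariant, and take the operators $a_\kappa$ of Lemma A.3 for $\varphi$ and an interval of length $L$. Apply the inequality in (5.5) to the vectors $a_\kappa\Omega$, sum over $\kappa$, divide by $L$, and let $L\to\infty$. The result is
$$0\le\varphi(\mathsf n)-\omega(\mathsf n)\le\frac{m'}{m}\big(\varphi(\mathsf h)-\omega(\mathsf h)\big).$$
By Proposition 5.4, $\omega$ is the only invariant state of minimal energy per site.

Lemma A.3 also shows that every invariant ground state has minimal energy per site. The average of a periodic ground state over its period is therefore $\omega$. Such a state is dominated by a multiple of $\omega$. Since $\omega_0$ and $\omega_1$ are pure and inequivalent, it is a convex combination of them. ∎

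### 5.6 The case of the eight-vertex model

*Proof of Corollary 2.2.* On a ring of length $L$, the row transfer matrix commutes [1, 2] with
$$H_L=\sum_j\Big(-(ab+cd)\sigma^1_j\sigma^1_{j+1}-(ab-cd)\sigma^2_j\sigma^2_{j+1}+\tfrac12(c^2+d^2-a^2-b^2)\sigma^3_j\sigma^3_{j+1}\Big).$$
A rotation about the third axis exchanges the first two couplings and fixes all $\sigma_j^3$. After this rotation, $c>a+b+d$ implies (2.1).

Both operators preserve the two eigenspaces of $\prod_j\sigma_j^3$. In each of them, $-H_L$ is irreducible with nonnegative off-diagonal entries. So $H_L$ has a unique ground state vector there, which is positive and translation invariant.

The transfer matrix has strictly positive entries in each of these eigenspaces, and both it and its transpose commute with $H_L$. The ground state vector is thus its left and right Perron–Frobenius vector. As the height tends to infinity, the row correlations tend to a convex combination of the expectations in these two vectors.

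Reversing one spin shows that their energies differ by $O(1)$. Hence, as $L\to\infty$, every limit point of the corresponding states is invariant and has minimal energy per site. By §5.5 it equals $\omega$. The last assertion follows from (5.7). ∎

## Appendix A. Almost local observables

Let $\mathfrak A_I$ be the algebra of the sites in $I$, and let $\mathbb E_I$ be the normalized partial trace over these sites. The Fréchet algebra $\mathfrak A_\infty$ consists of the elements for which all the norms
$$\|a\|_k=\|a\|+\sup_{r\ge1}\,r^k\,{\rm dist}(a,\mathfrak A_{[-r,r]})$$
are finite. Local elements are dense in it. The maps $(b,a)\mapsto\delta_b(a)$ and $a\mapsto[K,a]$ are continuous.

We use a standard consequence of the Lieb–Robinson bounds [21, 22]. A continuous path of self-adjoint $b_u\in\mathfrak A_\infty$ generates automorphisms $\alpha_u$ of $\mathfrak A$, commuting with $\theta$, such that $\partial_u\alpha_u=i\alpha_u\circ\delta_{b_u}$. These automorphisms and their inverses act equicontinuously on $\mathfrak A_\infty$, for bounded times and bounded sets of generators. In particular, Duhamel's formula applies to their dependence on a parameter.

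**Lemma A.1.** *The boost $K$ generates a group $\beta_t$ of automorphisms of $\mathfrak A$. It acts equicontinuously on $\mathfrak A_\infty$ for bounded $t$ and $\mathsf h$. For $a\in\mathfrak A_\infty$, the element $\beta_t(a)$ is $C^1$ in $(t,\mathsf h)$, and $\partial_t\beta_t(a)=i[K,\beta_t(a)]$.*

*Proof.* Let $\beta_t^{(r)}$ be generated by the terms of $K$ in $[-r,r]$, where $r$ is a power of $2$. The interactions in $[-4r,4r]$ have norm $O(r)$, so their Lieb–Robinson velocity is $O(r)$. There are therefore constants $t_0,C,\kappa>0$, independent of $r$, such that
$$\|\beta_t^{(4r)}(a)-\beta_t^{(2r)}(a)\|\le Ce^{-\kappa r}\|a\|\qquad(a\in\mathfrak A_{[-r,r]},\ |t|\le t_0).$$
Summing over $r,2r,4r,\dots$ gives a limit $\beta_t$. It also gives $\|\beta_t(a)\|_k\le C_k\|a\|_k$, and the same bound for the approximants. Hence convergence holds in $\mathfrak A_\infty$.

Composition extends these statements to all $t$. The differential equation and Duhamel's formula pass to the limit. ∎

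**Lemma A.2.** *Let $\nu$ be a continuous derivation of $\mathfrak A_\infty$ which commutes with $\theta$ and satisfies $\nu(a^*)=-\nu(a)^*$. Then $\nu=\delta_{\mathsf n}$ for the self-adjoint element*
$$\mathsf n=\mathbb E_{(-\infty,-1]}\Big(\tfrac14\sum_{a=1}^3\nu(\sigma_0^a)\sigma_0^a\Big)\in\mathfrak A_\infty .$$

*Proof.* For finite $I$, let $N_I$ be the average of $\nu(u)u^*$ over the Pauli strings $u$ supported in $I$. The product rule shows that $N_I$ is self-adjoint, that $\nu=[N_I,\,\cdot\,]$ on $\mathfrak A_I$, and that
$$N_{I\cup\{j\}}=N_I+\mathbb E_IN_{\{j\}}\qquad(j\notin I).$$
Thus $N_{[-L,L]}=\sum_{|j|\le L}\mathbb E_{[-L,j-1]}\theta^j(N_{\{0\}})$. The $j$-th term tends to $\theta^j(\mathsf n)$, and is almost localized at $j$ uniformly in $L$. Dominated convergence proves $\nu=\delta_{\mathsf n}$ on local elements, and hence on $\mathfrak A_\infty$. ∎

**Lemma A.3.** *Let $\varphi,\varphi'$ be translation invariant states. For each $L$ there are finitely many $a_\kappa\in\mathfrak A_{[1,L]}$, depending only on $\varphi$ and $L$, such that for every fixed $b\in\mathfrak A_\infty$,*
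$$\sum_\kappa\varphi'\big(a_\kappa^*\delta_b(a_\kappa)\big)=L\big(\varphi(b)-\varphi'(b)\big)+O(1).$$

*Proof.* Partial evaluation of the sites $[1,L]$ in the state $\varphi$ is a unital completely positive map. Write it as $\mathcal E(b)=\sum_\kappa a_\kappa^*ba_\kappa$. The left side equals
$$\sum_j\varphi'\big(\mathcal E(\theta^jb)-\theta^jb\big).$$
The summand is $\varphi(b)-\varphi'(b)$ for $j\in[1,L]$ and $0$ otherwise, up to an error which decreases faster than any power of the distance from $j$ to the endpoints. ∎

## References

1. B. Sutherland, Two-dimensional hydrogen bonded crystals without the ice rule, *J. Math. Phys.* 11 (1970), 3183–3186.
2. R. J. Baxter, *Exactly Solved Models in Statistical Mechanics*, Academic Press, 1982, Chapters 10 and 13.
3. R. J. Baxter and S. B. Kelland, Spontaneous polarization of the eight-vertex model, *J. Phys. C* 7 (1974), L403–L406.
4. H. Araki and T. Matsui, Ground states of the XY-model, *Commun. Math. Phys.* 101 (1985), 213–245.
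5. T. Kennedy and H. Tasaki, Hidden symmetry breaking and the Haldane phase in $S=1$ quantum spin chains, *Commun. Math. Phys.* 147 (1992), 431–484.
6. G. Benfatto, P. Falco and V. Mastropietro, Extended scaling relations for planar lattice models, *Commun. Math. Phys.* 292 (2009), 569–605.
7. M. Aizenman, H. Duminil-Copin and S. Warzel, Dimerization and Néel order in different quantum spin chains through a shared loop representation, *Ann. Henri Poincaré* 21 (2020), 2737–2774.
8. A. G. Izergin, N. Kitanine, J. M. Maillet and V. Terras, Spontaneous magnetization of the XXZ Heisenberg spin-1/2 chain, *Nucl. Phys. B* 554 (1999), 679–696.
9. K. K. Kozlowski, On condensation properties of Bethe roots associated with the XXZ chain, *Commun. Math. Phys.* 357 (2018), 1009–1069.
10. B. Davies, O. Foda, M. Jimbo, T. Miwa and A. Nakayashiki, Diagonalization of the XXZ Hamiltonian by vertex operators, *Commun. Math. Phys.* 151 (1993), 89–153.
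11. M. Jimbo and T. Miwa, *Algebraic Analysis of Solvable Lattice Models*, CBMS Regional Conference Series in Mathematics 85, AMS, 1995.
12. M. Jimbo, T. Miwa and A. Nakayashiki, Difference equations for the correlation functions of the eight-vertex model, *J. Phys. A* 26 (1993), 2199–2209.
13. M. Lashkevich and Ya. Pugai, Free field construction for correlation functions of the eight-vertex model, *Nucl. Phys. B* 516 (1998), 623–651.
14. E. Ercolessi, S. Evangelisti and F. Ravanini, Exact entanglement entropy of the XYZ model and its sine-Gordon limit, *Phys. Lett. A* 374 (2010), 2101–2105.
15. O. Foda, K. Iohara, M. Jimbo, R. Kedem, T. Miwa and H. Yan, Notes on highest weight modules of the elliptic algebra $\mathcal A_{q,p}(\widehat{sl}_2)$, *Prog. Theor. Phys. Suppl.* 118 (1995), 1–34.
16. M. Jimbo, H. Konno, S. Odake and J. Shiraishi, Quasi-Hopf twistors for elliptic quantum groups, *Transform. Groups* 4 (1999), 303–327; q-alg/9712029.
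17. P. Etingof, T. Schedler and O. Schiffmann, Explicit quantization of dynamical r-matrices for finite dimensional semisimple Lie algebras, *J. Amer. Math. Soc.* 13 (2000), 595–609.
18. M. Kashiwara, On crystal bases of the $q$-analogue of universal enveloping algebras, *Duke Math. J.* 63 (1991), 465–516.
19. H. B. Thacker, Corner transfer matrices and Lorentz invariance on a lattice, *Physica D* 18 (1986), 348–359.
20. M. B. Hastings and X.-G. Wen, Quasiadiabatic continuation of quantum states: the stability of topological ground-state degeneracy and emergent gauge invariance, *Phys. Rev. B* 72 (2005), 045141.
21. B. Nachtergaele, R. Sims and A. Young, Quasi-locality bounds for quantum lattice systems I, *J. Math. Phys.* 60 (2019), 061101.
22. A. Kapustin and N. Sopenko, Local Noether theorem for quantum lattice systems and topological invariants of gapped states, *J. Math. Phys.* 63 (2022), 091903.
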